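\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\FF}{\mathscr{F}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Canonical lifts of Jacobians of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an ordinary curve of genus $g$ in odd characteristic $p$. Katz asked whether the Serre--Tate canonical lift of the Jacobian of $X$ is again a Jacobian, and Dwork and Ogus showed that it is not when $X$ is general and $g\ge4$. We prove that once $g\ge 2^{10^8p^7}$ it is not a Jacobian for any $X$, even modulo $p^2$. This is a counterpart for ordinary curves of Ekedahl's bound on the genus of superspecial curves. It follows that curves with complex multiplication and good ordinary reduction at an unramified prime over $p$ have bounded genus. We also obtain a restriction on the canonical representation of every ordinary curve of large genus.
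\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\ge2$ over an algebraically closed field $k$ of characteristic $p>0$. The action of Frobenius on $H^1(X,\OO_X)$ singles out two extreme classes of curves: $X$ is \emph{superspecial} if the action is zero and \emph{ordinary} if it is bijective. Gunby, Smith and Yuan \cite{GSY} observed that if the canonical representation of $\Aut(X)$ on $H^0(X,\Omega_X)$ is irreducible, then $X$ lies in one of these classes, and they asked whether its genus is then bounded in terms of $p$. The two classes behave very differently. By a theorem of Ekedahl \cite{Eke}, every superspecial curve has $g\le p(p-1)/2$, whatever its automorphisms. Ordinary curves exist in every genus, and there the question has been approached by bounding $|\Aut(X)|$. It is settled by the recent subquadratic bound of Korchm\'aros and Timpanella \cite{KT}.

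This leaves the problem of finding an ordinary counterpart of Ekedahl's theorem itself, with a hypothesis on Frobenius and none on automorphisms. Ekedahl's bound is attained by the Fermat curve of degree $p+1$. The Fermat curve of degree $p-1$ is ordinary, and it too has an exceptional property: it lifts to characteristic zero together with the Frobenius of its Jacobian. Recall that an ordinary Jacobian $J$ has a \emph{canonical lift} $J^{\rm can}$, a principally polarized abelian scheme over the Witt vectors $W=W(k)$ to which Frobenius lifts \cite{Katz,MS}. Katz asked whether $J^{\rm can}$ is again a Jacobian; see \cite{OS}. Following Dwork and Ogus \cite{DO}, an ordinary curve is called \emph{pre-$W_2$-canonical} if this holds at least modulo $p^2$, that is, if the curve has a lift to $W_2=W/p^2$ whose Jacobian is $J^{\rm can}\otimes W_2$.

Dwork and Ogus showed that for odd $p$ a general curve of genus $g\ge4$ is not pre-$W_2$-canonical. Oort and Sekiguchi \cite{OS} independently answered Katz's question in the negative. The Dwork--Ogus obstruction has since been applied to families of covers of the line, by de Jong and Noot \cite{dJN} and by Moonen \cite{Moo} among others. In these applications one differentiates the obstruction along a family, which gives information about the general member and none about an individual curve. We prove a statement about all curves.

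\begin{thm}\label{main}
Let $p$ be an odd prime. A pre-$W_2$-canonical curve in characteristic $p$ has genus less than
\[ g_0(p)=2^{10^8p^7}. \]
More generally, if $\widetilde X$ is a smooth proper curve of genus at least $g_0(p)$ over $W_2$, then Frobenius does not lift to the Jacobian of $\widetilde X$.
\end{thm}

\begin{rmk}
The Fermat curve of degree $p-1$ shows that any such bound must grow at least quadratically in $p$ (Example \ref{fermat}). We do not expect our value of $g_0(p)$ to be near the truth, and we do not treat $p=2$.
\end{rmk}

We record three consequences, in each of which $p$ is odd. The first concerns Katz's question in characteristic zero.

\begin{cor}\label{generic}
If $X$ is ordinary, not hyperelliptic, and of genus at least $g_0(p)$, then the geometric generic fiber of $J^{\rm can}$, with its principal polarization, is not a Jacobian.
\end{cor}

The second concerns complex multiplication. Coleman \cite{Col} conjectured that in each large genus only finitely many curves have a CM Jacobian, and a proof for $g\ge1000$ has been announced by Chen \cite{Chen}. Such curves do exist in every genus. Imposing a condition at a single prime removes all of them in large genus.

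\begin{cor}\label{cm}
Let $Y$ be a curve over a number field whose Jacobian has complex multiplication over $\overline{\mathbb Q}$. If $Y$ has good ordinary reduction at a prime lying over $p$ with ramification index one, then its genus is less than $g_0(p)$.
\end{cor}

The third returns to the canonical representation. It makes no assumption on the size of the automorphism group.

\begin{cor}\label{rep}
Let $X$ be ordinary of genus at least $g_0(p)$, and let $V$ be its canonical representation. Then the kernel of $V\otimes V\to H^0(X,\Omega_X^{\otimes2})$ has the trivial representation of $\Aut(X)$ as a quotient. In particular, every group of automorphisms of order prime to $p$ preserves a nonzero bilinear form on $V$.
\end{cor}

The proof of Theorem \ref{main} rests on one construction. A lift of Frobenius to the Jacobian produces unexpected sections of the Frobenius pullback of the dual of every kernel bundle on $X$. Applied to a pencil of least degree, this shows that the gonality of $X$ exceeds $g/3p$ (Section \ref{sect:small}). On a curve of such large gonality, bundles of small slope have few sections, and we reach a contradiction by using the construction twice. The first use starts from the Koszul syzygies of a general line bundle of degree slightly above $g$, which we study in Section \ref{sect:general}. It yields a bundle of small slope with twice as many sections as its rank. The second use, in Section \ref{sect:proof}, shows that no such bundle can exist.

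\section{Preliminaries}\label{sect:prelim}

From now on $p$ is odd. We write $K$ for the canonical bundle of $X$, $V=H^0(X,K)$, and $\gamma$ for the gonality, the least degree of a nonconstant rational function. Thus $\gamma\le g$. Line bundles are sometimes written additively. If $H$ is a space of sections of a bundle, $H(-P)$ denotes the subspace vanishing at $P$.

\subsection{Vector bundles and gonality}

Let $\mu(E)$ be the slope of a vector bundle $E$ and $\mu_{\max}(E)$ its largest Harder--Narasimhan slope.

\begin{lem}\label{inj}
Let $E$ be a vector bundle and $w\ge1$ an integer with $\mu_{\max}(E)\le\gamma/w$.
\begin{enumerate}
\item If $U$ is a $w$-dimensional space of sections of a line bundle $A$, then $H^0(E)\otimes U\to H^0(E\otimes A)$ is injective.
\item If $E$ is globally generated, then $h^0(E)\le\rk E+(\deg E)/w$.
\end{enumerate}
\end{lem}

\begin{proof}
A nonzero element of the kernel in (1) is a nonzero map from $E^\vee$ to $\ker(U\otimes\OO\to A)$. The saturation $S$ of its image has rank less than $w$ and slope at least $-\gamma/w$, so $\deg S>-\gamma$. The map to a Grassmannian defined by $S\subset U\otimes\OO$ has Pl\"ucker degree less than $\gamma$, and is therefore constant. So $S=U_0\otimes\OO$ for a nonzero subspace $U_0\subset U$. This is absurd, as $S$ maps to zero in $A$.

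For (2), take $A$ of degree $g-1+w$ with $H^1(A)=0$. Then $H^1(E\otimes A)=0$, so $h^0(E\otimes A)=\deg E+w\rk E$. Now apply (1) with $U=H^0(A)$.
\end{proof}

For $\tau>0$, let $E^{>\tau}$ be the step of the Harder--Narasimhan filtration that collects the slopes greater than $\tau$. Then $\mu_{\max}(E/E^{>\tau})\le\tau$. If $E$ is globally generated, all its slopes are nonnegative, and therefore
\begin{equation}\label{HN}
\tau\rk E^{>\tau}\le\deg E,\qquad
\sum_{j\ge0}\frac{\gamma}{2^j}\,\rk E^{>\gamma/2^j}\le2\deg E.
\end{equation}
The second inequality holds because the numbers $\gamma/2^j$ less than a given slope have sum at most twice that slope.

\subsection{Frobenius and the Cartier operator}

Let $F$ be the absolute Frobenius and $C\colon F_*K\to K$ the Cartier operator. Its kernel $B$ is the sheaf of locally exact forms, and there is an exact sequence
\begin{equation}\label{Bseq}
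0\to\OO\to F_*\OO\xrightarrow{\,d\,}B\to0.
\end{equation}
For $\zeta\in H^1(\OO)$ and $\omega\in V$ we have $\langle F\zeta,\omega\rangle=\langle\zeta,C\omega\rangle^p$ by \cite{Ser}. Since $k$ is perfect, dimensions may be counted for $p$-linear maps as for linear ones.

For a section $s$ of $E$, write $s^p$ for its pullback to $F^*E$. These are the horizontal sections of the canonical connection $\nabla$ on $F^*E$. If $N\subset F^*E$ is a subbundle, then $\nabla$ induces an $\OO$-linear map $N\otimes K^{-1}\to F^*E/N$. Let $N^+/N$ be the saturation of its image. Then
\begin{equation}\label{plus}
\nabla N\subset N^+\otimes K,\qquad\rk N^+\le2\rk N.
\end{equation}
If the Harder--Narasimhan slopes of $N$ are nonnegative, every quotient bundle of $N\otimes K^{-1}$ has slope at least $-2g$, and so
\begin{equation}\label{plusdeg}
\deg N^+\ge-2g\rk N.
\end{equation}

Now let $X$ be ordinary. For a point $P$ with uniformizer $\pi_P$, let $\zeta_P\in H^1(\OO)$ be the unique class such that $F\zeta_P$ is the class of the principal part $1/\pi_P$ at $P$. Then
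\begin{equation}\label{zeta}
\langle\zeta_P,\omega\rangle^p=\frac{C^{-1}\omega}{d\pi_P}(P)\qquad(\omega\in V).
\end{equation}

\begin{lem}\label{eta}
Let $X$ be ordinary.
\begin{enumerate}
\item If $Z$ is an effective divisor and $\zeta_P$ maps to zero in $H^1(\OO(Z))$, then $\gamma\le p\deg Z+1$.
\item There are forms $\eta_P$, with a double pole at $P$ and no other pole, that have the following property. If $s_i\in H^0(E(-P_i))$ and $\sum s_i\zeta_{P_i}=0$ in $H^1(E)$, then $\sum s_i^p\eta_{P_i}=\nabla u$ for some $u\in H^0(F^*E)$.
\end{enumerate}
\end{lem}

\begin{proof}
Represent $\zeta_P$ by principal parts $(z_{P,x})_{x\in X}$. By definition there is a rational function $f_P$ such that $f_P-z_{P,x}^p$ is regular at each $x\ne P$ and has a simple pole at $x=P$. Thus $\eta_P=df_P$ has a double pole at $P$ and no other pole. In particular $f_P$ is not constant. In the situation of (1) we may take the poles of the $z_{P,x}$ to be bounded by $Z$, and then $\deg f_P\le p\deg Z+1$.

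In the situation of (2), there is a rational section $v$ of $E$ such that $\sum s_iz_{P_i,x}-v$ is regular at $x$ for every $x$. As $s_i$ vanishes at $P_i$, the section $u=\sum f_{P_i}s_i^p-v^p$ is regular everywhere, and it has the required derivative.
\end{proof}

\subsection{The obstruction class}

Let $M$ be the kernel of the evaluation map $V\otimes\OO\to K$. If $X$ is ordinary, there is an $\OO$-linear map
\[ \sigma\colon V\otimes\OO\to F_*K,\qquad\omega\otimes a\mapsto a^p\,C^{-1}\omega. \]
The composite $C\sigma$ is evaluation, so $\sigma(M)\subset B$.

\begin{defn}
For $X$ ordinary, let $o(X)\in\Ext^1(M,\OO)$ be the pullback of \eqref{Bseq} along $\sigma|_M$. Thus $o(X)=0$ if and only if there is an $\OO$-linear map $\lambda\colon M\to F_*\OO$ with $d\circ\lambda=\sigma|_M$.
\end{defn}

This class plays the role of the Dwork--Ogus obstruction. We need only the following implication, which comes from the usual comparison of Frobenius lifts, as in \cite{MS,Bui}.

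\begin{prop}\label{obstruction}
Suppose $X$ has a lift $\widetilde X$ to $W_2$ such that Frobenius lifts to the Jacobian $\widetilde J$ of $\widetilde X$. Then $X$ is ordinary and $o(X)=0$.
\end{prop}

\begin{proof}
Let $\Phi$ be the lift of Frobenius and $\iota\colon\widetilde X\to\widetilde J$ an Abel--Jacobi map. Modulo $p$ we have $\iota^*\Omega_J=V\otimes\OO$. On each affine open $\widetilde U\subset\widetilde X$ choose a lift $\phi$ of Frobenius. The maps $\Phi\iota$ and $\iota\phi$ agree modulo $p$, so
\[ (\Phi\iota)^*f-(\iota\phi)^*f=p\,\delta_U(df) \]
for a linear map $\delta_U\colon V\otimes\OO_U\to F_*\OO_U$. Changing $\phi$ alters $\delta_U$ by a map that factors through $K$. Hence the restrictions $\delta_U|_M$ glue to a map $\lambda\colon M\to F_*\OO$.

Pullback of $1$-forms by $\Phi\iota$ and by $\iota\phi$ is divisible by $p$. Differentiating the last display gives an equality
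\[ \tfrac1p(\Phi\iota)^*-\tfrac1p(\iota\phi)^*=d\circ\delta_U \]
of linear maps $V\otimes\OO_U\to F_*K_U$. The map $\frac1p(\iota\phi)^*$ vanishes on $M$, and its composite with $C$ is evaluation, because $\frac1p\phi^*dx-x^{p-1}dx$ is exact. So the globally defined map $\frac1p(\Phi\iota)^*$ restricts to $d\circ\lambda$ on $M$, and its composite with $C$ is also evaluation. Taking global sections, we see that $C$ is bijective on $V$ and that $\frac1p(\Phi\iota)^*=\sigma$.
\end{proof}

Suppose that $o(X)=0$, and fix $\lambda$. Let $E$ be a bundle generated by a space $H$ of global sections, and define $Q$ by
\[ 0\to Q^\vee\to H\otimes\OO\to E\to0. \]
We call $Q$ the \emph{dual span} of $(E,H)$. It is globally generated, $\deg Q=\deg E$, and the fiber of $Q^\vee$ at $P$ is $H(-P)$. Each $\theta\in\Hom(E,K)=H^1(E)^*$ induces a map $Q^\vee\to M$. Composing with $\lambda$, we obtain a section
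\[ \lambda_\theta\in\Hom(Q^\vee,F_*\OO)=H^0(F^*Q), \]
which is $p$-linear in $\theta$. For a local section $e=\sum s_i\otimes a_i$ of $Q^\vee$ we have
\[ \langle\nabla\lambda_\theta,e^p\rangle=d\langle\lambda_\theta,e^p\rangle=\sum a_i^p\,C^{-1}(\theta s_i). \]
Evaluating at $P$ and using \eqref{zeta} gives the basic formula
\begin{equation}\label{basic}
\Big\langle\frac{\nabla\lambda_\theta}{d\pi_P}(P),\,s^p\Big\rangle=\langle s\zeta_P,\theta\rangle^p\qquad\big(s\in H(-P)\big).
\end{equation}

\section{Curves of small gonality}\label{sect:small}

\begin{prop}\label{small}
If $X$ is ordinary and $o(X)=0$, then $g<3p\gamma$.
\end{prop}

\begin{proof}
Let $x$ be a function of degree $\gamma$ with polar divisor $D$. By minimality $h^0(D)=2$. For $\omega\in H^0(K-D)$ put
\[ f_\omega=\lambda(\omega\otimes x-x\omega\otimes1)\in H^0(pD). \]
Then $df_\omega=x^pC^{-1}\omega-C^{-1}(x\omega)$, so that
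\begin{equation}\label{pencil}
df_\omega=0\quad\Longrightarrow\quad C^{-1}\omega\in H^0(K-pD).
\end{equation}
Since $dH^0(pD)$ has dimension $h^0(pD)-2$, we get $h^0(K-D)-h^0(K-pD)\le h^0(pD)-2$. By Riemann--Roch this says
\begin{equation}\label{cliff}
h^0(pD)\ge2+(p-1)\gamma/2.
\end{equation}

Write $x_*\OO_X=\bigoplus_{i=1}^\gamma\OO_{\mathbb P^1}(-e_i)$, so that $g=\sum_{e_i>0}(e_i-1)$. Let $L_j\subset k(X)$ be the $k(x)$-span of $H^0(jD)$. Its dimension is $c_j=\#\{i:e_i\le j\}$. We have $c_0=c_1=1$ and $h^0(jD)=c_0+\dots+c_j$.

Suppose that $g\ge3p\gamma$. Then some $e_i$ exceeds $3p$, so there is a nonzero $k(x)$-linear functional $\varphi$ on $k(X)$ that kills $L_{3p}$. For $2j\le3p$, the space $L_j$ is isotropic for the nondegenerate form $\varphi(ab)$, and hence $c_j\le\gamma/2$. This applies to all $j\le\max(p,4)$. Comparison with \eqref{cliff} gives $c_2=\gamma/2$, and so $L_2=L_4=L_p$. As $L_2L_2\subset L_4$, this space is a subfield of index two. Thus $X$ has an involution fixing $H^0(pD)$ pointwise.

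If $\omega$ is anti-invariant under this involution, then $df_\omega$ is both invariant and anti-invariant, so it vanishes. By \eqref{pencil}, $C^{-1}$ embeds the anti-invariant part of $H^0(K-D)$ in that of $H^0(K-pD)$. These spaces are dual to $H^1(\mathscr A(1))$ and $H^1(\mathscr A(p))$, where $\mathscr A\ne0$ is the anti-invariant summand of $x_*\OO_X$. But $H^0(\mathscr A(p))=0$, so the dimension of the first exceeds that of the second by $(p-1)\rk\mathscr A$. This is a contradiction.
\end{proof}

\section{General line bundles}\label{sect:general}

In this section $X$ is any curve of genus $g\ge2$, and Frobenius plays no part. We work over an algebraically closed extension of $k$ of infinite transcendence degree. Points and line bundles called \emph{generic} are generic over $k$ and independent of all earlier choices. An open condition that holds generically holds for a general $k$-point.

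We say that a line bundle $A$ has \emph{level} $m$ if $\deg A=g-1+m$. If $A$ is generic of level $m$, then $h^0(A)=\max(m,0)$. If moreover $z$ is a generic point, then $A-z$ is generic of level $m-1$ and independent of $z$. We will track how certain spaces of sections grow with the level. Arguments of this type appear in the study of generic twists of vector bundles \cite{Ray} and of continuous rank functions \cite{BPS}.

\subsection{Quadrics}

The next lemma is due to Debarre and Fahlaoui \cite{DF} over $\mathbb C$. We include a proof valid in characteristic $p$.

\begin{lem}\label{DF}
Let $Y\subset\Pic^\delta(X)$ be a translate of an abelian subvariety whose generic member is effective. If $\delta<g$, then $\delta\ge2\dim Y$.
\end{lem}

\begin{proof}
Let $a=\dim Y$, and let $V_Y\subset V$ be the annihilator of the tangent space of $Y$. It has dimension $g-a$. Let $D$ be an effective divisor whose class is a generic point of $Y$. Near this point $h^0$ is constant on $Y$, so the section defining $D$ deforms in every tangent direction of $Y$. This means that $H^0(K-D)\subset V_Y$. Some $a$ of the points of $D$ are algebraically independent over $k$, and they impose $\min(a,g-a)$ conditions on $V_Y$. Hence
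\[ 0<g-\delta\le h^0(K-D)\le\max(g-2a,0).\qedhere \]
\end{proof}

\begin{prop}\label{quadrics}
If $\gamma\ge8m^2$ and $A$ is generic of level $m$, then the multiplication map $\operatorname{Sym}^2H^0(A)\to H^0(2A)$ is injective.
\end{prop}

\begin{proof}
Identify the kernel with the space $I(A)$ of symmetric sections of $A\boxtimes A$ on $X\times X$ that vanish on the diagonal $\Delta$. We suppose that $I(A)\ne0$ at level $m_0$, and prove that $\gamma<8m_0^2$.

\textbf{Step 1: Restriction to a fiber.} Fix a generic point $y$, and let $k_1$ be the algebraic closure of $k(y)$. For generic $A$, let $U(A)\subset H^0(A)$ be the restriction of $I(A)$ to $\{y\}\times X$. By symmetry there is an exact sequence
\begin{equation}\label{restr}
0\to I(A-y)\to I(A)\to U(A)\to0.
\end{equation}
For generic $z$ we have $U(A-z)\subset U(A)(-z)$. So the codimension of $U(A)$ in $H^0(A)$ is a nonincreasing function of the level from $m_0$ on, and it is less than $m_0$ at level $m_0$. Hence it takes the same value $\psi<m_0$ at two consecutive levels $m-1$ and $m$, where $m_0<m\le2m_0$. Fix a generic $A$ of level $m$, and put $u=\dim U(A)=m-\psi\ge2$. Then
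\begin{equation}\label{stable}
U(A-z)=U(A)(-z)\qquad\text{for generic }z.
\end{equation}

\textbf{Step 2: The restricted system is complete.} Let $Z_y$ be the base divisor of $U(A)$, and let $D=Z_y+D'$ be a generic member of this system. The field $k_1(D)$ has transcendence degree $g+u-1$ over $k_1$.

Let $z$ be any point of $D'$. The variety of pairs consisting of a member of $U(A)$ and a point of its moving part is a projective bundle over $X$. It is irreducible, so $(D,z)$ is a generic point of it. Thus $z$ is generic over $k_1(A)$. By \eqref{stable}, $D-z$ is a member of $U(A-z)$, and so $k_1(D-z)$ has transcendence degree at most $g+u-2$ over $k_1$. Therefore $z$ is transcendental over $k_1(D-z)$.

As this holds for every point of $D'$, these points are distinct and algebraically independent over $k_1(Z_y)$. Hence
\[ g+u-1=\deg D'+\trdeg\big(k_1(Z_y)/k_1\big). \]
On the other hand, $D'$ is a generic effective divisor with $h^0(D')\ge u\ge2$, so $h^0(D')=\deg D'-g+1$ and $\deg D'\ge g+u-1$. We conclude that $Z_y$ is defined over $k_1$, that $\deg Z_y=\psi$, and that
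\begin{equation}\label{complete}
U(A)=H^0(A-Z_y).
\end{equation}

Let $Z\subset X\times X$ be the fixed divisor of $I(A)$. Its fiber over $y$ is $Z_y$, which is defined over $k(A,y)\cap k_1=k(y)$. So the components of $Z$ that dominate the first factor are defined over $k$. By symmetry all of $Z$ is defined over $k$. If $Z$ contained a fiber $\{x_0\}\times X$, we would have $I(A)=I(A-x_0)$ with $A-x_0$ generic of level $m-1$, contrary to \eqref{restr}. So $Z$ is finite of degree $\psi$ over each factor. It contains $2\Delta$, since a symmetric section vanishes to even order along $\Delta$.

\textbf{Step 3: Riemann--Roch.} For generic $A'$ of level $j\ge m$, let $I_Z(A')$ be the space of symmetric sections of $A'\boxtimes A'$ vanishing on $Z$, and let $i(j)$ be its dimension. We claim that $I_Z(A')$ restricts onto $H^0(A'-Z_y)$. For $j=m$ this is \eqref{complete}. For $j>m$, the image contains the hyperplane $H^0(A'-z-Z_y)$ for every generic $z$, by induction, and the claim follows. As in \eqref{restr}, we deduce that $i(j)-i(j-1)=j-\psi$ for all $j>m$.

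The divisor $Z$ is pulled back from the symmetric square $X^{(2)}$, so $I_Z(A')$ is the space of sections of a line bundle on $X^{(2)}$. For large $j$ this line bundle has no higher cohomology, because the curves $x+X$ are ample. The canonical class of $X^{(2)}$ pulls back to $K\boxtimes K-\Delta$, and Riemann--Roch gives
\[ i(j)=\frac{j(j+1)}2-\psi j+\frac{Z^2-Z\cdot\Delta}4 \]
for large $j$. The right side also has increments $j-\psi$, so the formula holds down to $j=m$. Since $i(m)\ge0$,
\begin{equation}\label{ZD}
Z\cdot\Delta-Z^2\le2m(m+1)-4\psi m.
\end{equation}

\textbf{Step 4: Two determinants.} Put $Z_1=Z$ and $Z_2=Z-\Delta$. Both contain $\Delta$, and their degrees over each factor are $\psi_1=\psi$ and $\psi_2=\psi-1$. Let
\[ E_i(A)=\operatorname{pr}_{1*}\big((\operatorname{pr}_2^*A)|_{Z_i}\big). \]
This is a vector bundle of rank $\psi_i$. By adjunction and Riemann--Roch, its degree is $\delta_i=\psi_im-Z_i^2/2$. Using $\Delta^2=2-2g$ and \eqref{ZD}, we find
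\begin{equation}\label{sum}
\delta_1+\delta_2=(2\psi-1)m+Z\cdot\Delta-Z^2+g-1<g+2m^2.
\end{equation}

The map $H^0(A)\otimes\OO\to E_i(A)$ is generically surjective. Its kernel at $y$ is nonzero and consists of sections vanishing at $y$, so it varies with $y$. Hence $h^0(\det E_i(A))\ge2$, and $\delta_i\ge\gamma$.

As $A$ varies, $\det E_i(A)$ sweeps out a translate $Y_i$ of an abelian subvariety. The sequence $0\to\OO_\Delta(-Z_2)\to\OO_{Z_1}\to\OO_{Z_2}\to0$ shows that $\det E_1(A)-\det E_2(A)$ differs from $A$ by a constant. So $\dim Y_1+\dim Y_2\ge g$. If both $\delta_i$ are less than $g$, Lemma \ref{DF} gives $\delta_1+\delta_2\ge2g\ge g+\gamma$. If one of them is at least $g$, then again $\delta_1+\delta_2\ge g+\gamma$. Now \eqref{sum} gives $\gamma<2m^2\le8m_0^2$.
\end{proof}

\subsection{Cup products with Koszul syzygies}

Let $A$ be generic of level $m\ge3$. It is base point free, and we put
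\[ E_A=\ker\big(H^0(A)\otimes A\to A^{\otimes2}\big). \]
This bundle has rank $m-1$ and degree $(m-2)\deg A$. Its sections are the sections of $A\boxtimes A$ vanishing on $\Delta$. By exactness of the Koszul complex, it is generated by $\bigwedge^2H^0(A)$.

\begin{prop}\label{cup}
Let $m\ge3$ and $\gamma\ge128m^2$. Suppose that $\zeta\in H^1(\OO)$ has nonzero image in $H^1(\OO(Z))$ for every effective divisor $Z$ of degree less than $m$. Then for generic $A$ of level $m$, cup product with $\zeta$ is an injection $H^0(E_A)\to H^1(E_A)$.
\end{prop}

\begin{proof}
The hypothesis on $\zeta$ is preserved by extension of $k$. Let
\[ 0\to\OO\xrightarrow{\,\varepsilon\,}\FF\to\OO\to0 \]
be the extension with class $\zeta$. For generic $A$ of level at most $4m$, let $R(A)$ be the space of sections $b$ of $A\boxtimes A$ that lift to a section $\tilde b$ of $A\boxtimes(A\otimes\FF)$ vanishing on $\Delta$. This is the kernel of the cup product. By Proposition \ref{quadrics}, every section of $A\boxtimes A$ vanishing on $\Delta$ is antisymmetric. So $b$ is antisymmetric, and $\tilde b$ is unique up to adding $\varepsilon b'$ with $b'$ antisymmetric.

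Fix a generic point $y$, and a functional $\varphi$ on the fiber $\FF_y$, defined over $k(y)$, with $\varphi(\varepsilon)=1$. Trivializing $A$ at $y$, define
\[ \rho\colon R(A)\to H^0(A\otimes\FF),\qquad\rho(b)=\tilde b(y,\cdot)+\varepsilon\,\varphi\big(\tilde b(\cdot,y)\big). \]
This does not depend on the lift, because $b'(y,\cdot)+b'(\cdot,y)=0$. The projection of $\rho(b)$ to $H^0(A)$ is $b(y,\cdot)$. Let $U(A)$ now denote the image of $\rho$. Then
\begin{equation}\label{func}
R(A-y)\subset\ker\rho,\qquad U(A-z)\subset U(A)(-z)\quad\text{for generic }z.
\end{equation}
Let $S(A)\subset\FF$ be the smallest subbundle with $U(A)\subset H^0(A\otimes S(A))$. By \eqref{func}, $S(A-z)\subset S(A)$.

Suppose that $R(A)\ne0$ at level $m$. As $y$ is generic, $S(A)$ then has nonzero image in the quotient $\OO$ of $\FF$. There are two cases.

\textbf{Case I: $S$ has rank two at level $m+1$.} Then it has rank two at all levels from $m+1$ to $4m$, and at these levels a generic point imposes two conditions on $U(A)$. By \eqref{func}, $\dim U(A)\ge2j+1$ at level $m+j$, and so at level $4m$
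\[ \dim R(A)\ge\sum_{j=0}^{3m}(2j+1)=(3m+1)^2>\binom{4m}2. \]
This is impossible, as $R(A)\subset\bigwedge^2H^0(A)$.

\textbf{Case II: $S$ has rank one at level $m+1$.} For $A$ of level $m$ and generic $z,z'$ we then have $S(A)=S(A+z)=S(A+z-z')$. After $g$ such exchanges we reach a line bundle $A'$ of level $m$ that is generic over $k(y,A)$ and has $S(A')=S(A)$. Thus $H^0(A'\otimes S(A))\ne0$, which forces $\deg S(A)>-m$. The projection $\FF\to\OO$ identifies $S(A)$ with $\OO(-Z)$, where $Z$ is effective of degree less than $m$. The extension splits over $\OO(-Z)$, contrary to the hypothesis on $\zeta$.
\end{proof}

\section{Canonical lifts of ordinary Jacobians}\label{sect:proof}

By Proposition \ref{obstruction}, Theorem \ref{main} follows from the next statement.

\begin{thm}\label{nonzero}
If $X$ is ordinary and $g\ge g_0(p)$, then $o(X)\ne0$.
\end{thm}

We construct bundles of the following kind with small slope, and then show that their slope cannot be small.

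\begin{defn}
A \emph{balanced pair} $(E,H)$ consists of a vector bundle $E$ of rank $n\ge1$ and a $2n$-dimensional space $H$ of sections generating $E$, such that
\[ \dim\big(H\cap H^0(E')\big)\le2\rk E' \]
for every subbundle $E'\subset E$.
\end{defn}

\subsection{Existence of balanced pairs}

\begin{prop}\label{exist}
Let $X$ be ordinary with $o(X)=0$. Let $m\ge p$ be an integer with $\gamma\ge128m^2$. Then there is a balanced pair $(E,H)$ with $\mu(E)\le4pg/m$.
\end{prop}

\begin{proof}
Fix a point $P$. By Lemma \ref{eta}(1), the class $\zeta_P$ satisfies the hypothesis of Proposition \ref{cup}. Choose a base point free $A$ of level $m$, defined over $k$ and with $h^0(A)=m$, for which the conclusion of that proposition holds. Let $Q$ be the dual span of $\big(E_A,\bigwedge^2H^0(A)\big)$. It has rank $n=\binom{m-1}2$ and slope
\[ \mu(Q)=\frac{2(g-1+m)}{m-1}\le\frac{4g}m. \]

The map $s\mapsto s\zeta_P$ is injective on $H^0(E_A)$. By \eqref{basic} and Serre duality, the values $\nabla\lambda_\theta(P)$ for $\theta\in\Hom(E_A,K)$ therefore fill the fiber of $F^*Q\otimes K$ at $P$. Choose $n$ sections $\lambda_\theta$ whose derivatives at $P$ form a basis. As $Q$ is globally generated, we can also choose $n$ horizontal sections of $F^*Q$ whose values at $P$ form a basis. The span $H$ of these $2n$ sections maps isomorphically to the space of $1$-jets of $F^*Q$ at $P$.

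Let $E\subset F^*Q$ be the subsheaf generated by $H$. It agrees with $F^*Q$ near $P$, so it has rank $n$ and slope at most $p\mu(Q)$. The $1$-jets at $P$ of sections of a subbundle of rank $r$ lie in a space of dimension $2r$. Hence $(E,H)$ is balanced.
\end{proof}

\subsection{The slope of a balanced pair}

\begin{prop}\label{slope}
Let $X$ be ordinary with $o(X)=0$, and let $(E,H)$ be a balanced pair. Let $\kappa$ be a real number with $\kappa\ge p\mu(E)$ and $\kappa\ge\sqrt\gamma$. Let $\ell$ be the number of powers of two in the interval
\begin{equation}\label{interval}
\frac{136\kappa^2}\gamma\le w\le\frac\gamma{24\kappa}.
\end{equation}
If $\ell\ge2$, then $\ell\le544\,g\kappa^2/\gamma^2$.
\end{prop}

\begin{proof}
Let $n=\rk E$, and let $Q$ be the dual span of $(E,H)$. Both $F^*E$ and $F^*Q$ are globally generated of rank $n$ and degree at most $\kappa n$. They need not be semistable, so we first separate off their parts of large slope.

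By the second inequality in \eqref{HN}, there is a power of two $w$ in the interval \eqref{interval} such that $N=(F^*E)^{>\gamma/w}$ has rank
\begin{equation}\label{r}
r\le\frac{2\kappa nw}{\ell\gamma}\le\frac n{24}.
\end{equation}
By the first, $N'=(F^*Q)^{>\gamma/w}$ has rank $r'\le\kappa nw/\gamma\le n/24$. Note that $w\le\kappa$. Put
\[ t=\lceil16\kappa/w\rceil\le17\kappa/w. \]
Lemma \ref{inj}(2) gives
\begin{equation}\label{few}
h^0(F^*E/N),\ h^0(F^*Q/N')\ \le\ n+\frac{\kappa n}w\ \le\ \frac{tn}8.
\end{equation}

Choose distinct points $P_1,\dots,P_t$, and let $T=\bigoplus_iH(-P_i)$. This space has dimension $tn$. Consider the subspaces
\begin{align*}
T_0&=\Big\{(s_i)\in T:\ \sum s_i\zeta_{P_i}=0\text{ in }H^1(E)\Big\},\\
T_1&=\Big\{(s_i)\in T_0:\ \sum s_i^p\eta_{P_i}\in\nabla H^0(N)\Big\}.
\end{align*}
We bound $\dim T_1$ from both sides.

\textbf{Lower bound.} By \eqref{basic} and Serre duality, the codimension of $T_0$ in $T$ equals the rank of the map
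\[ \Hom(E,K)\to\bigoplus_i(F^*Q\otimes K)_{P_i},\qquad\theta\mapsto\big(\nabla\lambda_\theta(P_i)\big)_i. \]
By \eqref{few}, the $\theta$ with $\lambda_\theta\in H^0(N')$ form a subspace of codimension at most $tn/8$. For such $\theta$, the values $\nabla\lambda_\theta(P_i)$ lie in the fibers of $(N')^+\otimes K$, by \eqref{plus}. So $T_0$ has codimension at most $tn/8+2tr'$.

By Lemma \ref{eta}(2), each $(s_i)\in T_0$ has $\sum s_i^p\eta_{P_i}\in\nabla H^0(F^*E)$. So by \eqref{few} the codimension of $T_1$ in $T_0$ is at most $tn/8$. Altogether
\begin{equation}\label{lower}
\dim T_1\ge t\big(\tfrac34n-2r'\big).
\end{equation}

\textbf{Upper bound.} The bundle $F^*E/N^+$ is globally generated, and by \eqref{plusdeg} its degree is at most $\kappa n+2gr$. Define $N''\supset N^+$ by
\[ N''/N^+=(F^*E/N^+)^{>\gamma/t}. \]
By \eqref{HN} and \eqref{plus}, its rank satisfies
\[ r''\le2r+t(\kappa n+2gr)/\gamma. \]
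If $(s_i)\in T_1$, then $\sum s_i^p\eta_{P_i}$ is zero modulo $N''$. The $t$ forms $\eta_{P_i}$ have distinct poles, so they are linearly independent sections of $K(2\sum P_i)$. Since $\mu_{\max}(F^*E/N'')\le\gamma/t$, Lemma \ref{inj}(1) shows that each $s_i^p$ is a section of $N''$. The $s\in H$ with $s^p\in H^0(N'')$ lie in a subbundle of $E$ of rank at most $r''$. As the pair is balanced, they form a space of dimension at most $2r''$. Thus
\begin{equation}\label{upper}
\dim T_1\le2tr''.
\end{equation}

Combining \eqref{lower} and \eqref{upper}, we obtain
\[ \frac34n\le(2r'+4r)+\frac{2t\kappa n}\gamma+\frac{4tgr}\gamma. \]
The first term on the right is at most $n/4$. The second is at most $34\kappa^2n/(w\gamma)$, which is at most $n/4$ by \eqref{interval}. Hence, by \eqref{r},
\[ \frac n4\le\frac{4tgr}\gamma\le\frac{136\,g\kappa^2n}{\ell\gamma^2}.\qedhere \]
\end{proof}

\subsection{The genus bound and its consequences}

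\begin{proof}[Proof of Theorem \ref{nonzero}]
Suppose that $o(X)=0$ and $g\ge2^{10^8p^7}$. By Proposition \ref{small}, $\gamma>g/3p$. In particular $\gamma$ is large enough that $m=\lceil\sqrt\gamma/12\rceil$ satisfies $m\ge p$ and $128m^2\le\gamma$. Proposition \ref{exist} gives a balanced pair with
\[ \mu(E)\le4pg/m\le144p^2\sqrt\gamma. \]

Apply Proposition \ref{slope} with $\kappa=144p^3\sqrt\gamma$. The ratio of the endpoints of \eqref{interval} is
\[ \frac{\sqrt\gamma}{24\cdot136\cdot144^3\,p^9}>\frac{\sqrt\gamma}{10^{10}p^9}. \]
Therefore
\[ \ell\ge\tfrac12\log_2(g/3p)-\log_2(10^{10}p^9)-1>4\cdot10^7p^7. \]
But the proposition gives
\[ \ell\le544\cdot3p\cdot144^2p^6<3.4\cdot10^7p^7. \]
This contradiction proves Theorem \ref{nonzero}, and with it Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Suppose that the geometric generic fiber is the Jacobian of a curve. Over the ring of integers $R$ of a finite extension of $W[1/p]$, this curve has a stable model with Jacobian $J^{\rm can}\otimes R$. The special fiber has polarized Jacobian $J$, whose theta divisor is irreducible. So it is smooth, and by Torelli's theorem it is $X$. Thus the $W$-point of the deformation space of $J$ given by $J^{\rm can}$ comes from the deformation space of $X$ after base change to $R$.

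As $X$ is not hyperelliptic, Noether's theorem shows that the map of deformation spaces is injective on tangent spaces, so it is a closed immersion. Since $W\subset R$, the $W$-point itself comes from a deformation of $X$. Then $X$ is pre-$W_2$-canonical, contrary to Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cm}]
The curve has a smooth model over $W=W(\overline{\mathbb F}_p)$ with ordinary special fiber. The Serre--Tate parameters of its Jacobian lie in $1+pW$. The parameters of a CM lift of an ordinary abelian variety are roots of unity \cite[Section 3]{dJN}. For odd $p$ the group $1+pW$ has no torsion, so all the parameters equal $1$ and the Jacobian is the canonical lift. Theorem \ref{main} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rep}]
The class $o(X)$ is defined without choices, so it is invariant under $\Aut(X)$. It is nonzero by Theorem \ref{nonzero}. By Serre duality it is a linear functional on
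\[ H^0(M\otimes K)=\ker\big(V\otimes V\to H^0(2K)\big). \]
For a group of order prime to $p$, this functional extends to an invariant functional on $V\otimes V$ by averaging.
\end{proof}

\begin{ex}\label{fermat}
Let $p\ge5$. The Fermat curve $x^{p-1}+y^{p-1}=z^{p-1}$ is smooth over $\mathbb Z_p$, and its Jacobian has complex multiplication. Its reduction is ordinary, because $p$ splits completely in the field of $(p-1)$th roots of unity. By the proof of Corollary \ref{cm}, the reduction is pre-$W_2$-canonical. Its genus is $(p-2)(p-3)/2$. We do not know whether this is the largest possible genus for all large $p$, as the analogy with Ekedahl's theorem would suggest.
\end{ex}

\end{document}
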